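\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\A{\mathcal A}
\newcommand\B{\mathcal B}
\newcommand\C{\mathcal C}
\newcommand\D{\mathcal D}
\newcommand\Z{\mathcal Z}
\newcommand\her{\operatorname{her}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Gleason's theorem and preservers on effects]{Gleason's theorem and non-bijective preservers on $C^*$-algebra effects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study maps on the effects of a unital $C^*$-algebra without assuming bijectivity or continuity. The main result is a Gleason theorem: if the unit can be cut into sufficiently small commuting pieces, then all quasi-states are linear if and only if all $2$-quasitraces are. This solves the Mackey--Gleason problem for every properly infinite $C^*$-algebra, and for every exact $C^*$-algebra containing a unital copy of the Jiang--Su algebra or of a large matrix algebra. As an application we show that, on a properly infinite algebra, the order preserving maps which are modular on commuting effects are integrals of the fractional linear transformations found by Moln\'ar in the bijective case.
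\end{abstract}

\maketitle

\section{Introduction and Statements of the Results}

An effect in a unital $C^*$-algebra $\A$ is an element $a$ with $0\le a\le 1$. Effects represent yes-no measurements which may be unsharp. We denote their set by $E(\A)$, and by $E(H)$ if $\A=B(H)$.

Moln\'ar \cite{Mol} proved that, for $\dim H\ge2$, a bijection of $E(H)$ preserving order and zero product in both directions has the form $a\mapsto Uf_p(a)U^*$. Here $U$ is unitary or antiunitary, $p<1$, and
\[
f_p(t)=\frac{t}{tp+1-p}.
\]
From this he derived Ludwig's theorem on ortho-order automorphisms and the theorem of Gudder and Greechie on automorphisms of the sequential product $a\circ b=\sqrt a\,b\sqrt a$. He also proposed studying these maps in other settings. The bijective theory has since advanced considerably. Order isomorphisms were described by \v Semrl \cite{Sem} for Hilbert space effects and by Mori \cite{Mor} for von Neumann algebra effects; for $C^*$-algebras see \cite{ElK}. Much less is known without bijectivity, and the available descriptions mostly concern matrices \cite{MS,MV}.

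For non-bijective maps on $C^*$-algebra effects, already the scalar valued case contains an old problem. Call $\mu:\A_{sa}\to\mathbb R$ a \emph{quasi-state} if it is nonnegative on positive elements and
\[
\mu(a+b)=\mu(a)+\mu(b)\qquad\text{whenever }ab=ba.
\]
We impose no normalization. The \emph{Mackey--Gleason problem}, or quasi-linearity problem, asks when every quasi-state is linear.

Gleason's theorem \cite{Gle} gives a positive answer for $M_n(\mathbb C)$ with $n\ge3$. Christensen \cite{Chr} and Yeadon \cite{Yea} did the same for von Neumann algebras without type $\mathrm I_2$ summand, and Bunce and Wright \cite{BW92} extended this to vector valued measures. The study of general $C^*$-algebras goes back to Aarnes \cite{Aar}, who required linearity only on singly generated subalgebras. Bunce and Wright \cite{BW96} showed that, if $M_2(\mathbb C)$ is not a quotient of $\A$, a quasi-state is linear exactly when it is uniformly weakly continuous on the unit ball. Hamhalter \cite{Ham} treated properly infinite $AW^*$-algebras. To our knowledge, the problem has remained open for such basic examples as the Cuntz algebras, the Jiang--Su algebra $\Z$, and $C_r^*(\mathbb F_2)$.

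There is one evident necessary condition. A \emph{quasitrace} is a quasi-state $\tau$ with $\tau(x^*x)=\tau(xx^*)$ for all $x$. It is a \emph{$2$-quasitrace} if it extends from the upper left corner to a quasitrace on $M_2(\A)$. The question of their linearity goes back to Kaplansky, and Haagerup \cite{Haa} proved that all $2$-quasitraces on a unital exact $C^*$-algebra are linear. We show that for a large class of algebras there is no further obstruction.

Call a positive element $h\in\A$ \emph{small} if there are $x_1,\dots,x_{31}\in\A$ with
\[
hx_i=0,\qquad x_i^*x_j=\delta_{ij}h .
\]
We say that $\A$ is \emph{finely divisible} if it contains commuting positive elements $h_1,\dots,h_m$ such that
\begin{itemize}
\item[(a)] $h_1+\dots+h_m=1$, and $h_ih_j=0$ for $|i-j|\ge2$;
\item[(b)] each $h_i$ is full, that is, lies in no proper closed ideal;
\item[(c)] $\sum_{i\in J}h_i$ is small whenever $|J|\le12$.
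\end{itemize}
Our main theorem is the following.

\begin{theorem}\label{T:main}
For a finely divisible unital $C^*$-algebra $\A$ the following are equivalent.
\begin{itemize}
\item[(i)] Every $2$-quasitrace on $\A$ is linear.
\item[(ii)] Every quasi-state on $\A$ is linear.
\item[(iii)] For every Hilbert space $K$, every map $\phi:E(\A)\to E(K)$ satisfying
\begin{equation}\label{E:add}
\phi(a+b)=\phi(a)+\phi(b)\qquad(ab=ba,\ a+b\le1)
\end{equation}
extends to a positive linear map $\A\to B(K)$.
\end{itemize}
\end{theorem}

Fine divisibility passes from a unital subalgebra to the whole algebra, so it is easy to verify. Recall that $\A$ is properly infinite if it contains two isometries with orthogonal ranges.

\begin{proposition}\label{P:ex}
A unital $C^*$-algebra is finely divisible if it is properly infinite, or if it contains a unital copy of $\Z$, of $C_r^*(\mathbb F_2)$, or of $M_n(\mathbb C)$ with $n\ge384$.
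\end{proposition}

\begin{corollary}\label{C:gleason}
Every quasi-state is linear on each properly infinite unital $C^*$-algebra. The same holds on each unital exact $C^*$-algebra which
\begin{itemize}
\item[--] is $\Z$-stable, or
\item[--] has real rank zero and no nonzero finite dimensional representations, or
\item[--] is of the form $M_n(\B)$ with $n\ge384$, or
\item[--] is the reduced $C^*$-algebra of a discrete group containing $\mathbb F_2$.
\end{itemize}
\end{corollary}

On these algebras, morphisms of effects can be recognized from commuting pairs alone.

\begin{corollary}\label{C:jordan}
Let $\A$ be as in Corollary~\ref{C:gleason}. Suppose that $\phi:E(\A)\to E(K)$ satisfies \eqref{E:add} and $\phi(a\circ b)=\phi(a)\circ\phi(b)$ for commuting $a,b$. Then $\phi$ extends to a Jordan $*$-homomorphism. In particular, it preserves order, zero product, and all sequential products.
\end{corollary}

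We now return to the nonlinear maps of \cite{Mol}. Preserving order and zero product in one direction is too weak a condition for a structure theorem, since $a\mapsto g(a)a$ does so for every increasing function $g:E(\A)\to[0,1]$. Moln\'ar's maps, however, also satisfy the modular law
\begin{equation}\label{E:mod}
\phi(a\vee b)+\phi(a\wedge b)=\phi(a)+\phi(b)\qquad(ab=ba),
\end{equation}
where the maximum and minimum are taken in the commutative algebra generated by $a,b$. It turns out that, together with positive linear maps, they generate all order preserving solutions. We put $f_1=1$ on $]0,1[$.

\begin{theorem}\label{T:loewner}
Let $\A$ be a properly infinite unital $C^*$-algebra. Let $\phi:E(\A)\to E(K)$ satisfy $\phi(0)=0$, \eqref{E:mod}, and $a\le b\Rightarrow\phi(a)\le\phi(b)$. Then there is a positive linear map $\Phi:C_0(]-\infty,1],\A)\to B(K)$ such that
\begin{equation}\label{E:rep}
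\phi(a)=\Phi\bigl(p\mapsto f_p(a)\bigr)
\end{equation}
for every effect $a$ with spectrum in $]0,1[$.

If $\A$ is a von Neumann algebra, for example $B(H)$ with $\dim H=\infty$, then \eqref{E:mod} may be replaced by the condition that $\phi(a+b)=\phi(a)+\phi(b)$ whenever $ab=0$.
\end{theorem}

Conversely, \eqref{E:rep} always defines an order preserving modular map on those effects, because each $f_p$ is operator monotone. The maps of \cite{Mol} correspond to $\Phi$ being evaluation at a point followed by a Jordan $*$-automorphism.

\section{Proofs}

The proof of Theorem~\ref{T:main} has three stages. First we show that on a small hereditary subalgebra a quasi-state differs from a quasitrace by a linear functional. Next we glue the local functionals together. Finally we use positivity to pass from small elements to all elements. Gleason's theorem is needed only in finite dimensions.

We start with some conventions and known results. The restriction of a quasi-state $\mu$ to a commutative $C^*$-subalgebra is a positive linear functional. Hence $|\mu(a)|\le\mu(1)\|a\|$. If $g\ge0$ commutes with a subalgebra $\B$, then $x\mapsto\mu(gx)$ is a quasi-state on $\B$. When convenient, we put $\mu(a+ib)=\mu(a)+i\mu(b)$ for self-adjoint $a,b$. Bounded linear functionals are extended normally to the bidual. We write $\her(h)=\overline{h\A h}$ and denote matrix units by $e_{ij}$. Besides the density theorem of Kaplansky and the approximation theorem of Dixmier, we use the following.

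\begin{itemize}
\item[(F1)] Every quasi-state on $M_n(\mathbb C)$, $n\ge3$, is linear \cite{Gle}.
\item[(F2)] A $2$-quasitrace on a unital $C^*$-algebra $\B$ extends from the upper left corner to a quasitrace on $M_n(\B)$ for every $n$ \cite[Proposition II.4.1]{BH}.
\item[(F3)] A group of affine isometries of the predual of a von Neumann algebra has a fixed point if it has a bounded orbit \cite[Theorem A]{BGM}.
\item[(F4)] A bounded nonnegative function on $]0,1[$ which is matrix monotone of every order equals $\int f_p\,d\nu(p)$ for a unique finite positive measure $\nu$ on $]-\infty,1]$. This is L\"owner's theorem, in the form used in \cite{KA}, after the substitution $t\mapsto t/(1-t)$.
\end{itemize}

The key step is the next lemma. Its device of adding auxiliary orthogonal vectors is in the spirit of the dilations in \cite{Chr} and of the work of Gudder and Strawther \cite{GS} on orthogonally additive functions.

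\begin{lemma}\label{L:diff}
Let $\B$ be a unital $C^*$-algebra and $\mu$ a quasi-state on $M_8(\B)$. Then $a\mapsto\mu(a\otimes e_{11})-\mu(a\otimes e_{22})$ is linear on $\B_{sa}$.
\end{lemma}

\begin{proof}
Put $\sigma=e_{12}+e_{21}$, which is unitarily equivalent to $e_{11}-e_{22}$ in $M_8(\mathbb C)$. After conjugating $\mu$ by a scalar unitary, it suffices to prove that $a\mapsto\mu(a\otimes\sigma)$ is linear.

Let $e=1\otimes e_{11}$. We call the elements of $(1-e)M_8(\B)e$ columns, and we set $F(v)=\mu(v+v^*)$ for a column $v$. Suppose that $W$ is a complex space of columns of finite dimension $d\ge2$, with $v^*w\in\mathbb Ce$ for all $v,w\in W$. Then $W$ generates a copy of $M_{d+1}(\mathbb C)$. By (F1), $F$ is real linear on $W$.

Let $u_1,\dots,u_6$ be unitaries of $\B$ with $\sum c_iu_i=0$, where $c=(1,1,1,1,-1,-1)$. Put $x_i=u_i\otimes e_{21}$. We claim that
\begin{equation}\label{E:six}
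\sum_i c_iF(x_i)=0.
\end{equation}
Let $P\in M_6(\mathbb C)$ be the projection onto $c^\perp$. The matrix $G=[u_i^*u_j]$ satisfies $0\le G\le6$ and $Gc=0$, so $G\le6P$. Let $y_i$ be the $i$th column of $(6P-G)^{1/2}$, placed in rows $3,\dots,8$ of the first column. Then $\sum c_iy_i=0$ and, for either choice of sign,
\[
(x_i\pm y_i)^*(x_j\pm y_j)=6P_{ij}\,e .
\]
Thus the $x_i\pm y_i$ span a five dimensional space $W$ as above, which gives
\[
\sum_i c_iF(x_i\pm y_i)=0.
\]
We also have $x_i^*x_i=e$, $x_i^*y_i=0$ and $y_i^*y_i=4e$. Hence $F(x_i\pm y_i)=F(x_i)\pm F(y_i)$. Adding the two displayed equalities with opposite signs yields \eqref{E:six}.

For a self-adjoint contraction $a$, let $u_a=a+i\sqrt{1-a^2}$ and
\[
\Gamma(a)=\tfrac12\bigl(F(u_a\otimes e_{21})+F(u_a^*\otimes e_{21})\bigr).
\]
Since $u_a+u_a^*=2a$, equality \eqref{E:six} shows that $\Gamma(a+b)=\Gamma(a)+\Gamma(b)$ whenever $a,b,a+b$ are contractions. Moreover, $|\Gamma(a)|\le\mu(1)$. So $\Gamma$ extends to a linear functional on $\B_{sa}$ of norm at most $\mu(1)$, and $\Gamma(1)=\mu(1\otimes\sigma)$.

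It remains to show that $\Gamma(a)=\mu(a\otimes\sigma)$ for a fixed self-adjoint contraction $a$. Identify $C^*(1,a)$ with $C(X)$, where $X$ is the spectrum of $a$. Take a finite partition of unity $(g_k)$ in $C(X)$ with nonempty supports of diameter at most $\eps$, and choose $t_k$ in the support of $g_k$. Apply the above construction to the quasi-states $x\mapsto\mu((g_k\otimes1)x)$ on $M_8(C(X))$. We obtain linear functionals $\Gamma_k$ on $C(X)_{sa}$ with
\[
\|\Gamma_k\|\le\mu(g_k\otimes1),\qquad \Gamma_k(1)=\mu(g_k\otimes\sigma).
\]
For self-adjoint $x\in M_8(C(X))$, the elements $(g_k\otimes1)x$ commute and have sum $x$. Therefore $\sum_k\Gamma_k(a)=\Gamma(a)$.

By its definition, the value of $\Gamma_k$ at a contraction depends only on the restriction of that contraction to the support of $g_k$. On this set $a$ agrees with a contraction whose distance from the constant $t_k$ is at most $\eps$. It follows that $|\Gamma_k(a)-t_k\Gamma_k(1)|\le\eps\mu(g_k\otimes1)$. Summing over $k$, we get
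\[
\Bigl|\Gamma(a)-\mu\Bigl(\sum_kt_kg_k\otimes\sigma\Bigr)\Bigr|\le\eps\mu(1).
\]
The element $\sum t_kg_k\otimes\sigma$ commutes with $a\otimes\sigma$ and lies within $\eps$ of it. Letting $\eps\to0$ finishes the proof.
\end{proof}

In the following argument, (F3) is used as it was in \cite{BGM} for derivations.

\begin{proposition}\label{P:corner}
Let $\B$ be a unital $C^*$-algebra and $\mu$ a quasi-state on $M_{32}(\B)$. Then $b\mapsto\mu(b\otimes e_{11})$ is the sum of a $2$-quasitrace on $\B$ and a bounded linear functional.
\end{proposition}

\begin{proof}
Put $\C=M_4(\B)$ and identify $M_{32}(\B)$ with $M_8(\C)$. Let $\nu$ be the restriction of $\mu$ to the upper left copy of $\C$. For a unitary $u\in\C$, apply Lemma~\ref{L:diff} to $\mu$ and to $\mu\circ\Ad\operatorname{diag}(u,1,\dots,1)$. Subtracting, we see that $\nu\circ\Ad u-\nu$ is linear. Its norm is at most $2\nu(1)$. Hence the maps
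\[
\varphi\longmapsto\varphi\circ\Ad u+(\nu\circ\Ad u-\nu)
\]
form a group of affine isometries of the dual space of $\C$, and the orbit of $0$ is bounded. By (F3) there is a fixed point $\varphi$, which we may replace by its hermitian part. Thus $\nu+\varphi$ is unitarily invariant.

Let $T$ be the map on $\C^{**}$ which is the centre valued trace on the finite summand and zero on the properly infinite summand. Then $\varphi\circ T$ is a bounded hermitian trace. Consequently
\[
\tau=\nu+\varphi-\varphi\circ T
\]
is unitarily invariant on $\C_{sa}$, and is bounded and linear on commutative subalgebras. We show that its restriction to the corner $\C_0=M_2(\B)$ is a quasitrace.

Let $c\in\C_0$ be positive. For every unitary $u\in\C$ we have
\[
(\nu+\varphi)(c)=(\nu+\varphi)(ucu^*)\ge\varphi(ucu^*).
\]
By Kaplansky's theorem, $(\nu+\varphi)(c)\ge\varphi(ucu^*)$ holds for all unitaries $u\in\C^{**}$ as well. Now $T(c)$ lies in the closed convex hull of the elements $ucu^*$. On the finite summand this is Dixmier's theorem. On the properly infinite summand, the unit of $\C_0$ is equivalent to its complement, so this complement contains arbitrarily many orthogonal copies of it. There $c$ has arbitrarily many mutually orthogonal unitary conjugates, and their averages tend to $0$. We conclude that $\tau(c)\ge0$.

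Finally, take $x\in\C_0$ and $\delta>0$, and let $v=x\max(|x|,\delta)^{-1}$. In $\C=M_2(\C_0)$, the unitary
\[
\begin{pmatrix}\sqrt{1-v^*v}&-v^*\\ v&\sqrt{1-vv^*}\end{pmatrix}
\]
conjugates $(x^*x-\delta^2)_+\oplus0$ into $0\oplus(xx^*-\delta^2)_+$. Exchanging the two coordinates and letting $\delta\to0$, we obtain $\tau(x^*x)=\tau(xx^*)$. So $\tau$ restricts to a $2$-quasitrace on $\B$, and $\nu-\tau$ is linear.
\end{proof}

\begin{lemma}\label{L:local}
Suppose that all $2$-quasitraces on $\A$ are linear. Let $h,k\in E(\A)$ satisfy $kh=h$, where $h$ is full and $k$ is small. Then, for every invertible $g\in\A$, every quasi-state $\mu$ on $\A$ is linear on $g\her(h)g^*$.
\end{lemma}

\begin{proof}
Put
\[
\D=g\her(h)g^*=\her(ghg^*),\qquad \D'=g\her(k)g^*=\her(gkg^*).
\]
Then $\D\subset\D'$. We first construct a $*$-homomorphism $\theta:M_{32}(\D')\to\A$ with $\theta(d\otimes e_{11})=d$.

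Let $x_1,\dots,x_{31}$ witness that $k$ is small. Put $y_0=gk^{1/2}$ and $y_j=(g^*)^{-1}x_j$ for $j\ge1$, and form the row $Y=(y_0,\dots,y_{31})$. Since $y_0^*y_j=0$ for $j\ge1$, the matrix $Y^*Y$ is the direct sum of $y_0^*y_0$ and a $31\times31$ block. It lies between two positive multiples of $k\otimes1$, so it generates the hereditary subalgebra $M_{32}(\her(k))$. Let $Y=V|Y|$ be the polar decomposition over $\A^{**}$. Then $d\mapsto VdV^*$ embeds $M_{32}(\her(k))$ in $\A$. The first entry of $V$ is the polar part of $y_0$, so the upper left corner is mapped onto $\her(y_0y_0^*)=\D'$. Identifying this corner with $\D'$ gives $\theta$.

Next, $S=kg^*gk+1-k^2$ is positive and invertible, and $z=gkS^{-1}kg^*$ is a positive contraction in $\D'$. From $Sh=kg^*gh$ we get $zgh=gh$. Hence $z$ acts as a unit on $\D$. In particular, it commutes with $\B=\D+\mathbb C1$, and
\[
x\longmapsto\mu\bigl(\theta((z\otimes1)x)\bigr)
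\]
is a quasi-state on $M_{32}(\B)$ whose value at $d\otimes e_{11}$ is $\mu(d)$ for $d\in\D$. By Proposition~\ref{P:corner}, there is a $2$-quasitrace $\tau$ on $\B$ such that $\mu-\tau$ is linear on $\D$.

As $ghg^*$ is full, there is a finite column $w$, say of length $n$, with entries in $\overline{\D\A}$ and $w^*w=1$. The map $a\mapsto waw^*$ is a $*$-homomorphism of $\A$ into $M_n(\D)$. Extend $\tau$ to $M_{2n}(\B)$ by (F2). Then $a\mapsto\tau(waw^*)$ is a $2$-quasitrace on $\A$, so it is linear. For positive $d\in\D$, the column $wd^{1/2}$ has entries in $\D$, and therefore
\[
\tau(wdw^*)=\tau(d^{1/2}w^*wd^{1/2})=\tau(d).
\]
Thus $\tau$ is linear on $\D$, and so is $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The implication (ii)$\Rightarrow$(i) is trivial, and (iii)$\Rightarrow$(ii) is the case $K=\mathbb C$ after rescaling.

Assume (ii), and let $\phi$ satisfy \eqref{E:add}. For $\xi\in K$, the function $\psi=\langle\phi(\cdot)\xi,\xi\rangle$ extends to a quasi-state by the formula $a\mapsto n\psi(a_+/n)-n\psi(a_-/n)$, where $n>\|a\|$ is an integer. Hence $\phi$ is additive on all pairs of effects with sum at most $1$, and so extends to a positive linear map. This gives (iii).

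Now assume (i), and let $\mu$ be a quasi-state. Choose $h_1,\dots,h_m$ as in the definition of fine divisibility. For a set $I$ of indices, put $h_I=\sum_{i\in I}h_i$ and $\D_I=\her(h_I)$. If $1\le|I|\le4$, the set $J$ of indices at distance at most one from $I$ has at most twelve elements, and $h_Jh_I=h_I$. By Lemma~\ref{L:local}, $\mu$ is linear on $g\D_Ig^*$ for every invertible $g$.

\smallskip
\emph{Step 1: gluing.} For invertible $g$, define $\lambda_g$ by
\[
\lambda_g(gxg^*)=\sum_{i,j}\mu(gh_ixh_jg^*)\qquad(x\in\A).
\]
This is a bounded hermitian linear functional, because $h_ixh_j\in\D_{\{i,j\}}$. Since the $h_i$ commute, $h_i\D_Ih_j\subset\D_I$. It follows that
\begin{equation}\label{E:agree}
\lambda_g=\mu\quad\text{on }g\D_Ig^*\qquad(|I|\le4).
\end{equation}
Call an invertible element \emph{elementary} if it belongs to $1+\D_{\{r,s\}}$ for some $r,s$. If $w$ is such an element, then
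\[
w\D_{\{i,j\}}w^*\subset\D_{\{i,j,r,s\}} .
\]
By \eqref{E:agree}, both $\lambda_{gw}$ and $\lambda_g$ agree with $\mu$ on the algebras $gw\D_{\{i,j\}}(gw)^*$. These algebras span $\A$, so $\lambda_{gw}=\lambda_g$. Writing $\lambda=\lambda_1$, we conclude that $\lambda_g=\lambda$ for every product $g$ of elementary elements.

\smallskip
\emph{Step 2: if $c=yh_ic$ for some $y\in\A$ and some $i$, then $\mu(cc^*)=\lambda(cc^*)$.} Let $I$ be the set of indices at distance at most one from $i$. The elements $n_j=h_jyh_i$, $j\notin I$, satisfy $n_jn_l=0$ for all $j,l\notin I$. Hence each $1+n_j$ is elementary, and their product is
\[
g=1+(1-h_I)yh_i .
\]
Using $h_ih_I=h_i$, we compute $gh_Ic=h_Ic+(1-h_I)c=c$. So $cc^*\in g\D_Ig^*$, and Step 1 applies.

\smallskip
\emph{Step 3: if $z,f\in E(\A)$ satisfy $zf=f$, and $q\in\A^{**}$ is the support projection of $f$, then $\mu(z)\ge\lambda(q)$.} Define $q_1,\dots,q_m$ recursively, taking for $q_i$ the left support of $(q-q_1-\dots-q_{i-1})h_i$. These projections are mutually orthogonal, and the support of $q_ih_iq_i$ is $q_i$. The projection $q-\sum q_i$ annihilates every $h_i$, so it is zero.

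By Kaplansky's theorem, there is a bounded net $(s_\alpha)$ of self-adjoint elements of $\her(f)$ converging strongly to $\sum_i iq_i$. Choose continuous functions $\chi_i:\mathbb R\to[0,1]$ with $\chi_i(i)=1$ and support in $]i-\frac12,i+\frac12[$. For each $\alpha$, the effects $d_i=\chi_i(s_\alpha)\in\her(f)$ are mutually orthogonal. Along the net, $d_i\to q_i$ strongly.

Let $\gamma:[0,1]\to[0,1]$ be continuous and vanish near $0$, and put
\[
c_i=d_i\gamma(d_ih_id_i).
\]
Take a continuous function $\beta$ with $\beta(t)=1/t$ on the support of $\gamma$. Then $c_i=yh_ic_i$ for $y=d_i\beta(d_ih_id_i)d_i$, so Step 2 applies to $c_i$. The elements $c_ic_i^*$ are mutually orthogonal effects in $\her(f)$, and $z$ acts as a unit on them. Their sum therefore commutes with $z$ and is at most $z$. This gives
\[
\mu(z)\ge\sum_i\mu(c_ic_i^*)=\sum_i\lambda(c_ic_i^*).
\]
Along the net, the right side converges to $\sum_i\lambda(\gamma(q_ih_iq_i)^2)$. Letting $\gamma$ increase to the characteristic function of $]0,1]$, we obtain $\mu(z)\ge\sum_i\lambda(q_i)=\lambda(q)$.

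\smallskip
\emph{Step 4: $\mu=\lambda$.} Let $a\in E(\A)$ and $N\in\mathbb N$. For $j=1,\dots,N$, put $z_j=\min\{1,(Na-j+1)_+\}$, and let $r_j\in\A^{**}$ be the support projection of $(a-j/N)_+$. Step 3 gives $\mu(z_j)\ge\lambda(r_j)$. We have
\[
a=\frac1N\sum_jz_j,\qquad\Bigl\|a-\frac1N\sum_jr_j\Bigr\|\le\frac1N .
\]
Letting $N\to\infty$, we find $\mu(a)\ge\lambda(a)$. On the other hand,
\[
\mu(1)=\sum_i\mu(h_i)=\sum_i\lambda(h_i)=\lambda(1).
\]
Applying the inequality to $1-a$ therefore gives $\mu(a)=\lambda(a)$. Hence $\mu$ is linear.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:ex}]
In $M_n(\mathbb C)$ with $n\ge384=12\cdot32$, take $h_i=e_{ii}$.

If $\A$ is properly infinite, choose isometries $s_1,s_2,\dots$ with orthogonal ranges. Let $h_i=s_is_i^*$ for $i\le12$, and let $h_{13}=1-\sum_{i\le12}h_i$. These projections are full. If $|J|\le12$, pick $j\le13$ outside $J$. The elements $x_l=s_js_lh_J$ show that $h_J$ is small.

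Finally, let $\A$ be $\Z$ or $C_r^*(\mathbb F_2)$. Each is simple, has a unique tracial state $\tau$, and contains a unital copy of $C[0,1]$ on which $\tau$ is Lebesgue measure. For $\Z$ see \cite{Ror04}; in the group case, take a suitable function of a generator. Both algebras have strict comparison, by \cite{Ror04} and \cite{AGKP} respectively. Together with \cite[Proposition 2.4]{Ror92}, this gives the following. If $f,g\in C[0,1]$ are nonnegative and $\{f>0\}$ has smaller measure than $\{g>0\}$, then $(f-1)_+=x^*x$ for some $x\in\A$ with $xx^*\in\her(g)$.

Let $h_1,\dots,h_{1000}$ be the partition of unity by tent functions at equally spaced nodes of $[0,1]$. Conditions (a) and (b) are clear. If $|J|\le12$, the support of $h_J$ has measure less than $1/33$. So $h_J=(f-1)_+$ for some $f\ge0$ such that $\{f>0\}$ has measure less than $1/33$. The complement of the support of $h_J$ contains $31$ disjoint open sets of measure greater than $1/33$. Comparing $f$ with functions that are positive exactly on these sets produces $x_1,\dots,x_{31}$.
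\end{proof}

\begin{proof}[Proofs of Corollaries~\ref{C:gleason} and \ref{C:jordan}]
All the algebras listed are finely divisible by Proposition~\ref{P:ex}. In the real rank zero case we use the theorem of Elliott and R\o rdam \cite{ER} that such an algebra contains $\Z$ unitally. On a properly infinite algebra, a quasitrace satisfies $\tau(1)\ge2\tau(1)$ and hence vanishes. On an exact algebra, $2$-quasitraces are linear by \cite{Haa}. So Theorem~\ref{T:main} yields Corollary~\ref{C:gleason}.

In Corollary~\ref{C:jordan}, $\phi$ extends to a positive linear map $L$. Taking $b=a$ gives $L(a^2)=L(a)^2$ for effects, and hence for all positive $a$. By polarization, $L$ is a Jordan $*$-homomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:loewner}]
Fix a positive normal functional $\omega$ on $B(K)$. Put $\psi=\omega\circ\phi$ and
\[
\psi_-(a)=\lim_{\eps\downarrow0}\psi((a-\eps)_+).
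\]
The function $\psi_-$ is increasing on commuting pairs and on pairs of invertible effects. It satisfies $\psi_-((a-\eps)_+)\to\psi_-(a)$ as $\eps\downarrow0$, and it inherits the modular law.

The modular law for $\psi_-$ also follows from the alternative hypothesis in a von Neumann algebra. Indeed, that hypothesis gives \eqref{E:mod} for commuting effects with finite spectra. For arbitrary commuting $a,b$, choose such effects $a_\eps,b_\eps$ in the abelian von Neumann algebra generated by $a,b$, with
\[
(a-2\eps)_+\le a_\eps\le(a-\eps)_+
\]
and similarly for $b$. Then let $\eps\downarrow0$.

We first represent $\psi_-$ by measures on subgraphs, as in Kindler's proof of the Daniell--Stone theorem \cite{Kin}. Let $\C=C(X)$ be a commutative unital $C^*$-subalgebra. The sets
\[
S(f)=\{(x,s)\in X\times[0,1[\ :\ s<f(x)\}\qquad(f\in E(\C))
\]
form a lattice, on which $S(f)\mapsto\psi_-(f)$ is increasing and modular and vanishes at $\emptyset$. Such a function extends uniquely to a finitely additive positive measure on the generated algebra of sets \cite{Pet}. The members of this algebra are finite disjoint unions of differences $S(f)\setminus S(g)$.

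Each such difference contains the compact set $\{g\le s\le f-\eps\}$. This set in turn contains $S((f-\eps)_+)\setminus S(g)$, whose measure tends to that of $S(f)\setminus S(g)$. By the compact class criterion, the measure is countably additive. Let $\kappa_\C$ be its extension to the generated $\sigma$-algebra, which contains all Baire rectangles.

By uniqueness, the measures $\kappa_\C$ are compatible with inclusions of subalgebras. Hence
\[
\rho_t(a)=\int_{X\times[0,t[}a(x)\,d\kappa_\C(x,s)\qquad(a\in\C_{sa},\ 0<t\le1)
\]
defines quasi-states $\rho_t$ on $\A$. By Corollary~\ref{C:gleason} they are positive linear functionals, and clearly $\rho_t\le\rho_1$. For mutually orthogonal projections $P_k$ and numbers $t_k\in\,]0,1[$, we have
\begin{equation}\label{E:step}
\psi_-\Bigl(\sum_kt_kP_k\Bigr)=\sum_k\rho_{t_k}(P_k).
\end{equation}

We claim that, for each $b\in E(\A)$, the function $F(t)=\rho_t(b)$ is matrix monotone of every order on $]0,1[$. Given $n$ and $\eps>0$, there are isometries $s_1,\dots,s_n$ with orthogonal ranges such that $R=\sum s_js_j^*$ satisfies $\rho_1(R)<\eps$. To find them, split a long family of such isometries into groups of $n$. Put
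\[
v_1=(1-R)b^{1/2}+s_1\bigl(1-b^{1/2}(1-R)b^{1/2}\bigr)^{1/2},\qquad v_j=s_j\quad(j\ge2).
\]
These are isometries with orthogonal ranges. So $\theta(y)=\sum y_{ij}v_iv_j^*$ is a $*$-homomorphism $M_n(\mathbb C)\to\A$, and
\[
(1-R)\theta(y)(1-R)=y_{11}(1-R)b(1-R).
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{E:cs}
|\rho_t(\theta(y))-y_{11}\rho_t(b)|\le4\|y\|\sqrt{\eps\rho_1(1)}.
\end{equation}
Let $y\le y'$ be hermitian matrices with spectra in $]0,1[$. Then
\[
\psi_-\bigl(\theta(y)+\tfrac12(1-\theta(1))\bigr)\le\psi_-\bigl(\theta(y')+\tfrac12(1-\theta(1))\bigr).
\]
Evaluate both sides by \eqref{E:step}, apply \eqref{E:cs} to the spectral projections of $y$ and $y'$, and let $\eps\to0$. We get $F(y)_{11}\le F(y')_{11}$. This holds in every orthonormal basis, which proves the claim.

By (F4), $\rho_t(b)=\int f_p(t)\,d\nu_b(p)$ for $0<t<1$. By uniqueness, the positive measure $\nu_b$ is additive and positively homogeneous in $b$, and its mass is at most $\psi(1)$. So there is a positive functional $\Phi_\omega$ on $C_0(]-\infty,1],\A)$, of norm at most $\psi(1)$, with $\Phi_\omega(g\otimes b)=\int g\,d\nu_b$.

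Let $a$ have spectrum $X\subset\,]0,1[$, and put $\C=C^*(1,a)$. On $\C$-valued functions, $\Phi_\omega$ is integration against a measure $\pi$ on $]-\infty,1]\times X$. For Borel sets $U\subset X$ and $0<t<1$, we have
\[
\kappa_\C(U\times[0,t[)=\int_{]-\infty,1]\times U}f_p(t)\,d\pi .
\]
Approximating the identity function of $X$ from above and below by step functions, we obtain
\[
\psi_-(a)=\kappa_\C(S(a))=\int f_p(x)\,d\pi(p,x)=\Phi_\omega\bigl(p\mapsto f_p(a)\bigr).
\]
The last expression is continuous in $a$, and $\psi_-(a)\le\psi(a)\le\psi_-(a+\eps)$ for small $\eps>0$. Hence it equals $\psi(a)$.

Every step of the construction is additive and positively homogeneous in $\omega$. So there is a positive linear map $\Phi$ into $B(K)$ with $\Phi_\omega=\omega\circ\Phi$ for all $\omega$, and \eqref{E:rep} follows.
\end{proof}

We close by indicating the limits of these results. Theorem~\ref{T:loewner} fails as soon as $\A$ has a tracial state $\tau$. For any continuous increasing $f:[0,1]\to[0,1]$ with $f(0)=0$, the function $a\mapsto\tau(f(a))$ is order preserving and modular, whereas \eqref{E:rep} forces analyticity along the scalars.

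In Theorem~\ref{T:main}, the condition on quasitraces is necessary. Some further hypothesis is needed as well, as $M_2(\mathbb C)$ shows. We have not tried to optimize the constants in the definition of fine divisibility. Our argument does not settle the Mackey--Gleason problem for algebras lacking this property, for instance for $M_3(\B)$ with an arbitrary exact $\B$.

\end{document}
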